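\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xcolor,mdframed}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\Conn}{\textnormal{\textsc{Connectivity}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Deterministic Connectivity in the Broadcast Congested Clique\\
Requires $\Omega(\log\log n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study graph connectivity in the broadcast congested clique. Each vertex of an $n$-vertex graph knows its own neighbors and broadcasts an $s$-bit message in every round. Together, the vertices must decide whether the graph is connected.

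\smallskip
With shared randomness, one round with $s=O(\log^3 n)$ is enough. The best deterministic protocols take $O(\log n/\log\log n)$ rounds with $s=O(\log n)$, or $r$ rounds with $s=O(n^{1/r}\log n)$. Polynomial lower bounds on $s$ were recently proved for one round, but even two deterministic rounds with polylogarithmic messages had not been ruled out.

\smallskip
We prove that deterministic protocols with $s\ge\log n$ need $\Omega\big(\log\frac{\log n}{\log s}\big)$ rounds. Thus polylogarithmic messages require $\Omega(\log\log n)$ rounds, and a constant number of rounds is achievable if and only if $s=n^{\Omega(1)}$.
\end{abstract}

\section{Introduction}

Connectivity is one of the most basic questions about a graph whose edges are spread over many machines. We study it in the broadcast congested clique~\cite{DKO14}. Here each vertex of an $n$-vertex graph is a player who knows its own neighbors. In every round, all players simultaneously broadcast a message of $s$ bits. The one-round case is also called distributed sketching.

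With shared randomness, the sketch of Ahn, Guha and McGregor~\cite{AGM12} finds a spanning forest in one round with $s=O(\log^3 n)$. This is optimal for one round~\cite{NY19,Yu21}. With private randomness, one more round suffices to share a seed.

The known deterministic protocols are much slower. Montealegre and Todinca~\cite{MT16} use $r$ rounds with $s=O(n^{1/r}\log n)$, and Jurdzi\'nski and Nowicki~\cite{JN17} use $O(\log n/\log\log n)$ rounds with $s=O(\log n)$. For one round, Robinson and Tan~\cite{RT26} recently proved polynomial lower bounds on $s$ for protocols with tiny error, and hence for deterministic ones. For more rounds, the best bound is $\Omega(\frac{\log n}{s})$ rounds, due to Pai and Pemmaraju~\cite{PP20}. It is at most a constant once a message can hold the name of a vertex. Splitting the vertices between two parties cannot improve it, because two parties can decide connectivity with $O(n\log n)$ bits. These works leave the following question open.

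\begin{quote}
\centering\itshape
Can connectivity be decided deterministically in a constant number of rounds with messages of logarithmic, or polylogarithmic, length?
\end{quote}

\subsection{Our Contributions}

We show that it cannot, even with messages of length $n^{o(1)}$.

\begin{mdframed}[backgroundcolor=lightgray!40,hidealllines=true]
\begin{result}\label{res:main}
For all large $n$ and all $s\ge\log n$, every deterministic protocol for connectivity with $s$-bit messages takes at least $\log_{15}\big(\frac{\log n}{\log s}\big)-1$ rounds.
\end{result}
\end{mdframed}

To our knowledge, this is the first super-constant round lower bound for connectivity with $s=\Omega(\log n)$. Together with~\cite{MT16}, it shows that deterministic constant-round protocols exist exactly when $s=n^{\Omega(1)}$. With $O(\log^3 n)$-bit messages, it separates one randomized round from $\Omega(\log\log n)$ deterministic rounds. The bound extends to spanning forests, to bipartiteness, and to randomized protocols with error $2^{-n^{\Omega(1)}}$ (Corollary~\ref{cor:more}).

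We do not determine the exact number of rounds. For $s=\Theta(\log n)$ it now lies between $\Omega(\log\log n)$ and $O(\log n/\log\log n)$.

\subsection{Our Techniques}

Our argument has parallels with Ye's lower bound for deterministic streaming independent sets~\cite{Ye25}, which builds on Assadi, Chen and Sun~\cite{ACS22}. A deterministic algorithm can rely on a non-edge only if it is absent from \emph{every} input consistent with the messages. Such pairs form the \emph{missing graph}. Since an algorithm may use any part of the missing graph, Ye's adversary has to spoil all of it at once. It imposes a Tur\'an-type structure of many small vertex groups, fixes a message shared by many inputs, and sets aside the vertices on which that message is informative. It then inserts further edges by hand, after the message is fixed.

Our adversary faces a similar task. A protocol that answers ``disconnected'' needs an entire cut in its missing graph, and it may use any cut. However, the streaming adversary is finished with a player once that player has spoken. Our players speak again, and every edge is seen by two of them. So we need different lemmas and a stronger conclusion: the graphs consistent with the first round must encode \emph{all} graphs on a smaller vertex set. We obtain it in two steps.

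First, we split the vertices into small clusters and fix their first messages so that no pair of clusters is known to be non-adjacent. Any one pair can be joined without changing a message. If we regard each cluster as a single vertex, we get a protocol in which a vertex of degree one sends the same first message as an isolated vertex.

Second, we hide arbitrary neighborhoods. Each vertex attaches a suitable set of private leaves to itself, so that its first message takes a prescribed value whatever its real neighbors are. This uses a version of the compression lemma of~\cite{ACS22} for patterns of edges. Ordinarily the leaves would report that they are attached, but the first step has silenced them. They do speak in later rounds, so we draw the set of leaves from a short list. Announcing its index lets everyone simulate them.

The first round is now the same on all inputs and can be deleted. Each deletion costs a polynomial loss in $n$ and $s$, which gives Result~\ref{res:main}.

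\subsection{Related Works}

The closest lower bounds are the one-round bounds of~\cite{NY19,Yu21,RT25,RT26}. Our clusters use a layout due to Nelson and Yu~\cite{NY19}, in which many vertices have both private neighbors and neighbors in a small shared set. Robinson and Tan~\cite{RT25} combine a similar layout with indistinguishable neighborhoods across a random partition, to prove a deterministic bound for $k$-edge connectivity. For one-round upper bounds, Holm et al.~\cite{HKTZZ19} achieve $O(\sqrt n\log n)$ bits with private coins, and Holm and Lolck~\cite{HL26} achieve $n/3+O(\log n)$ bits deterministically.

Hiding real neighbors among private ones is the basis of the round elimination arguments for matching~\cite{ANRW15} and maximal independent set~\cite{AKZ22}. Those bounds hold for randomized protocols, so by~\cite{AGM12} they have no analogue for connectivity. Applying hypercontractivity to the inputs that share a message follows~\cite{GKKRW07}, and controlling their Fourier $\ell_1$-norm follows~\cite{KK19}. We also use the spread lemma from work on sunflowers~\cite{ALWZ21,Rao20,BCW21}.

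\section{Preliminaries}

\textbf{Notation.} Logarithms are to base $2$ unless indicated, and $[k]=\{1,\dots,k\}$. We write $2^U$ for the family of subsets of $U$ and $\sd$ for symmetric difference. Graphs are simple and undirected. The neighborhood of $v$ in $G$ is $N_G(v)$. For graphs $G,F$ on the same vertices, $G\cup F$ contains the edges of both.

For $g:2^U\to\mathbb R$, norms and expectations refer to a uniformly random $Y\subseteq U$. Put $\chi_T(Y)=(-1)^{|T\cap Y|}$ and $\hat g(T)=\E[g\chi_T]$, so that $g=\sum_T\hat g(T)\chi_T$. We use two known results.

\begin{proposition}[Hypercontractivity; see {\cite[Chapter 9]{OD14}}]\label{prop:hyper}
For every $g:2^U\to\mathbb R$ and $0<\gamma\le1$,
\[
\sum_{T\subseteq U}\gamma^{|T|}\,\hat g(T)^2\le\|g\|_{1+\gamma}^2 .
\]
\end{proposition}

A family of $k$-element sets is \emph{$\kappa$-spread} if it has at least $\kappa^k$ members and every nonempty set $T$ lies in at most $\kappa^{k-|T|}$ of them.

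\begin{proposition}[Spread lemma~\cite{Rao20,BCW21}]\label{prop:spread}
There is an integer constant $C\ge1$ with the following property. Let $k\ge1$, $0<\delta,\varepsilon\le\frac12$ and $\kappa\ge C\delta^{-1}\log(k/\varepsilon)$. Let $\mathcal Q$ be a $\kappa$-spread family of $k$-subsets of a finite set $X$. If $B$ contains each element of $X$ independently with probability $\delta$, then $B$ contains a member of $\mathcal Q$ with probability at least $1-\varepsilon$.
\end{proposition}

This is usually stated for $k\ge2$. For $k=1$ it follows from $(1-\delta)^\kappa\le\varepsilon$. Throughout the paper, $C$ denotes this constant.

\subsection{The Communication Complexity of Connectivity}

We prove the lower bound for a promise version of the problem.

\begin{mdframed}
For integers $n\ge2$, $s\ge1$ and $r\ge0$, the game $\Conn(n,s,r)$ is as follows.
\begin{enumerate}
\item The input is a graph $G$ on $[n]$. Vertex $v$ knows $v$ and $N_G(v)$.
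\item In each of $r$ rounds, every vertex broadcasts $s$ bits. Its message is an arbitrary deterministic function of its input and of all messages from earlier rounds.
\item The answer is a function of the transcript. It must be \textsc{yes} if $G$ is connected, and \textsc{no} if the \emph{terminals} $1$ and $2$ lie in different components.
\end{enumerate}
\end{mdframed}

Every connectivity protocol solves this game. If vertices may also use their own inputs when answering, one more round makes their answers public. Shorter messages can always be padded. We record a routine simulation argument.

\begin{lemma}\label{lem:sim}
Let $\Pi$ be an $r$-round protocol on a vertex set $V$ with $s$-bit messages. Let $H\mapsto G(H)$ map graphs on $W$ to graphs on $V$, and let $(Z_w)_{w\in W}$ be disjoint subsets of $V$ of size at most $z$. Suppose that, in $G(H)$, the neighborhoods of the vertices in $Z_w$ depend only on $N_H(w)$, and the neighborhoods of the vertices outside $\bigcup_w Z_w$ do not depend on $H$.

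Then there is an $r$-round protocol on $W$ with $zs$-bit messages whose transcript on $H$ determines the transcript of $\Pi$ on $G(H)$. The first message of $w$ is the list of first messages of $Z_w$.
\end{lemma}
\begin{proof}
In each round, $w$ broadcasts the messages of the vertices in $Z_w$. Every remaining vertex has a fixed neighborhood, so everyone can compute its message from the earlier rounds.
\end{proof}

Our adversary will insert edges after it has examined the first round. The next definition allows this.

\begin{definition}
An \emph{$(n,s,r)$-scheme} on an $n$-element set $V$ consists of an $r$-round protocol $\Pi_{F,\sigma,\tau}$ with $s$-bit messages for every graph $F$ on $V$ and all distinct $\sigma,\tau\in V$, such that:
\begin{enumerate}
\item On input $G$, the protocol answers \textsc{yes} if $G\cup F$ is connected, and \textsc{no} if $\sigma$ and $\tau$ lie in different components of $G\cup F$.
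\item The first message of $v$ is $f_v(N_G(v))$, for a function $f_v$ that does not depend on $(F,\sigma,\tau)$.
\end{enumerate}
The scheme is \emph{leaf-blind} if $f_v(\{u\})=f_v(\emptyset)$ for all $u\ne v$.
\end{definition}

\begin{lemma}\label{lem:twin}
If $n\ge2n_1+2$, a protocol for $\Conn(n,s,r)$ yields an $(n_1,s,r)$-scheme.
\end{lemma}
\begin{proof}
Among the non-terminal vertices, choose a set $V$ of size $n_1$ and a distinct twin $v'\notin V$ for each $v\in V$. Given $G,F,\sigma,\tau$, place $G$ on $V$, place a copy of $F$ on the twins, and join each $v$ to $v'$. Join terminal $1$ to $\sigma'$, terminal $2$ to $\tau'$, and all unused vertices to terminal $1$.

This graph is connected exactly when $G\cup F$ is. It separates the terminals exactly when $G\cup F$ separates $\sigma$ from $\tau$. For fixed $(F,\sigma,\tau)$, apply Lemma~\ref{lem:sim} with $Z_v=\{v\}$. The neighborhood of $v\in V$ is $N_G(v)\cup\{v'\}$, so its first message does not depend on $(F,\sigma,\tau)$.
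\end{proof}

\subsection{Missing Patterns and a Compression Lemma}

The compression lemma of~\cite{ACS22} finds a message $M$ for which few edges are missing, that is, absent from all inputs with message $M$. We need a message for which no \emph{pattern} on a chosen set $A$ of edges is missing: each subset of $A$ should extend to an input with message $M$. We also need the extensions to come from a short list.

\begin{lemma}[Compression lemma for patterns]\label{lem:pattern}
Let $a,s\ge1$ be integers, let $|U|=m\ge128a^2s$, and let $f:2^U\to\{0,1\}^s$. There is a message $M$ such that, with probability at least $\frac12$, a uniformly random $a$-subset $A\subseteq U$ has the following property:
\begin{itemize}
\item[$(*)$] There is a list of at most $a2^{s+1}$ subsets of $U\setminus A$ such that every $Y\subseteq A$ satisfies $f(Y\cup P)=M$ for some $P$ in the list.
\end{itemize}
\end{lemma}
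\begin{proof}
Let $M$ be a most frequent value of $f$, and let $\mu\ge2^{-s}$ be its frequency. Put $g=\mathbf 1[f=M]/\mu$, so that $\hat g(\emptyset)=1$. For $\gamma=1/s$ we have $\|g\|_{1+\gamma}=\mu^{-\gamma/(1+\gamma)}\le2$. Proposition~\ref{prop:hyper} gives
\[
\sum_T s^{-|T|}\hat g(T)^2\le4 .
\]
A fixed set $T$ lies in $A$ with probability at most $(a/m)^{|T|}$. By Cauchy--Schwarz,
\begin{align*}
\E_A\sum_{\emptyset\ne T\subseteq A}|\hat g(T)|
&\le\Big(\sum_T s^{-|T|}\hat g(T)^2\Big)^{1/2}
   \Big(\sum_{T\ne\emptyset}\big(sa^2/m^2\big)^{|T|}\Big)^{1/2}\\
&\le2\Big(\big(1+sa^2/m^2\big)^m-1\Big)^{1/2}
 \le2\big(e^{1/128}-1\big)^{1/2}\le\frac14 .
\end{align*}
By Markov's inequality, $\sum_{\emptyset\ne T\subseteq A}|\hat g(T)|\le\frac12$ with probability at least $\frac12$. Fix such a set $A$. For every $Y\subseteq A$ and a uniformly random $P\subseteq U\setminus A$,
\[
\Pr_P[f(Y\cup P)=M]=\mu\,\E_P\,g(Y\cup P)
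=\mu\sum_{T\subseteq A}\hat g(T)\chi_T(Y)\ge\frac\mu2\ge2^{-s-1}.
\]
Draw $a2^{s+1}$ sets $P$ independently. They all fail for a given $Y$ with probability at most $e^{-a}$. Since $2^ae^{-a}<1$, some list works for every $Y$.
\end{proof}

\section{Emptying the Missing Graph Between Clusters}

In this section we turn an arbitrary scheme into a leaf-blind one. Its vertices will be clusters of the original vertices, any two of which can be joined without changing their first messages.

Fix an integer $K\ge2$ and an $(n,s,r)$-scheme on $V$ with first-round functions $f_v$, where
\begin{equation}\label{eq:size}
s\ge\log n\qquad\text{and}\qquad n\ge4000\,C^2Ks^6 .
\end{equation}
Set
\[
h=32Cs^2,\qquad t=3hs,\qquad q=4Kts,\qquad \kappa=Cqs .
\]
Choose disjoint sets $R,X\subseteq V$ with $|R|=Kt$ and $|X|=8s\kappa=hq/4$. They fit in $V$, since $|R|=96CKs^3$ and $|X|=3072C^2Ks^6$. Note that $K\le q\le n\le2^s$. We call the vertices of $R$ \emph{movers}.

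\subsection{Hiding a Move from the Mover}

We first find $K$ small groups in $X$ such that each mover can attach to any one of them and send the same message.

\begin{lemma}\label{lem:movers}
There are pairwise disjoint subsets $(P_i)_{i\in R}$ and $B_1,\dots,B_K$ of $X$, and nonempty sets $Q_{ij}\subseteq B_j$ for $i\in R$ and $j\in[K]$, such that:
\begin{enumerate}
\item $|B_j|\le h$ for every $j$.
\item For every $i\in R$, the message $f_i(P_i\cup Q_{ij})$ is the same for all $j\in[K]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We choose the sets $P_i$ one at a time, each of size less than $s$. When we reach $i$, let $X_i$ be $X$ with the earlier sets removed. Then $|X_i|\ge|X|-Kts\ge|X|/2$, so $X_i$ has at least $(|X|/(2s))^s=(4\kappa)^s$ subsets of size $s$. Hence $f_i$ is constant on a family $\mathcal F$ of at least $(2\kappa)^s>\kappa^s$ such subsets.

Let $P_i$ be an inclusion-maximal set that lies in more than $\kappa^{s-|P_i|}$ members of $\mathcal F$. The empty set has this property and no set of size at least $s$ does. Thus $P_i$ exists, $P_i\subseteq X_i$, and $k_i:=s-|P_i|\ge1$. By maximality,
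\[
\mathcal Q_i=\{Y\setminus P_i: P_i\subseteq Y\in\mathcal F\}
\]
is a $\kappa$-spread family of $k_i$-sets. Moreover, $f_i(P_i\cup Q)$ is the same for all $Q\in\mathcal Q_i$.

Now place each element of $X$ in one of $q$ groups, independently and uniformly. For a fixed group $B$, each of the following events has probability at most $\frac14$.
\begin{itemize}
\item $B$ meets $\bigcup_iP_i$. Indeed, this union has at most $Kts=q/4$ elements.
\item $|B|>h$. Indeed, $\E|B|=h/4$.
\item For some $i\in R$, the set $B$ contains no member of $\mathcal Q_i$. Here we apply Proposition~\ref{prop:spread} with $\delta=1/q$ and $\varepsilon=1/(4Kt)$, and take a union bound over $i$. The proposition applies because $\log(k_i/\varepsilon)\le\log q\le s$.
\end{itemize}
In expectation, at least $q/4\ge K$ groups avoid all three events. Fix an outcome with $K$ such groups $B_1,\dots,B_K$, and let $Q_{ij}$ be a member of $\mathcal Q_i$ inside $B_j$.
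\end{proof}

\subsection{Hiding an Exchange from the Groups}

We say that mover $i$ \emph{visits} group $j$ if it is joined to all of $Q_{ij}$. The vertices of $B_j$ will have no edges other than those from visits. For $S\subseteq R$, let
\[
g_j(S)=\Big(f_w\big(\{i\in S: w\in Q_{ij}\}\big)\Big)_{w\in B_j}
\]
be their first messages when $S$ is the set of visitors. The function $g_j$ takes at most $2^{hs}$ values. We now give each mover a home group, so that any two groups can exchange some of their movers unnoticed.

\begin{lemma}\label{lem:exchange}
There is a partition $R=S_1\cup\dots\cup S_K$ into sets of size $t$ with the following property. For all $j\ne k$ there is a nonempty set $D_{jk}=D_{kj}\subseteq S_j\cup S_k$ such that
\[
g_j(S_j\sd D_{jk})=g_j(S_j)\qquad\text{and}\qquad g_k(S_k\sd D_{jk})=g_k(S_k).
\]
\end{lemma}
\begin{proof}
Choose the partition uniformly at random. Fix $j<k$ and condition on $W=S_j\cup S_k$. Then $S_j$ is uniform among the $\binom{2t}{t}\ge2^t$ subsets of $W$ of size $t$. On these subsets, consider the map
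\[
S\longmapsto\big(g_j(S),\,g_k(W\setminus S)\big).
\]
It takes at most $2^{2hs}$ values, so at most $2^{2hs}$ subsets share their value with no other subset. The probability that $S_j$ is one of these is at most $2^{2hs-t}=2^{-hs}$. There are fewer than $K^2\le2^{2s}\le2^{hs}$ pairs $j<k$, so some partition avoids this event for all of them.

Fix that partition. For each pair $j<k$, take $S'\ne S_j$ with the same value as $S_j$, and put $D_{jk}=D_{kj}=S_j\sd S'$. Then $S_j\sd D_{jk}=S'$ and $S_k\sd D_{jk}=W\setminus S'$, which gives both equalities.
\end{proof}

We use one exchange to represent one edge of a graph on $[K]$.

\begin{lemma}\label{lem:blind}
Under~\eqref{eq:size}, an $(n,s,r)$-scheme yields a leaf-blind $(K,128Cs^4,r)$-scheme.
\end{lemma}
\begin{proof}
For a graph $H$ on $[K]$, define the visitors of group $j$ to be
\[
T_j(H)=\Big(S_j\setminus\bigcup_{k\in N_H(j)}D_{jk}\Big)\ \cup\ \bigcup_{k\in N_H(j)}\big(D_{jk}\cap S_k\big).
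\]
Let $G(H)$ be the graph on $V$ that joins each mover $i$ to $P_i$, and to $Q_{ij}$ for every $j$ with $i\in T_j(H)$. It has no other edges. Define the \emph{cluster} $Z_j=S_j\cup B_j$, which has size at most $t+h\le128Cs^3$.

\emph{Locality.} The neighborhoods of the vertices in $B_j$ are determined by $T_j(H)$, which depends only on $N_H(j)$. A mover $i\in S_j$ visits a group $k\ne j$ exactly when $k\in N_H(j)$ and $i\in D_{jk}$. It visits $j$ exactly when there is no such $k$. So its neighborhood also depends only on $N_H(j)$. A vertex outside the clusters has neighborhood $\{i\}$ if it lies in $P_i$, and is isolated otherwise. Thus Lemma~\ref{lem:sim} applies.

\emph{Correctness.} Extend the clusters to a partition $V_1,\dots,V_K$ of $V$. Add $P_i$ to $Z_j$ for each $i\in S_j$, and put all remaining vertices in $V_1$. An edge of $G(H)$ between $V_j$ and $V_k$ must come from a mover of one cluster visiting the other. Since $D_{jk}$ and all sets $Q_{ij}$ are nonempty, such an edge exists if and only if $jk$ is an edge of $H$.

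Given a graph $F'$ on $[K]$ and distinct $\sigma',\tau'\in[K]$, let $F$ consist of a spanning path on each $V_j$ and one edge between $V_j$ and $V_k$ for each edge $jk$ of $F'$. Pick $\sigma\in V_{\sigma'}$ and $\tau\in V_{\tau'}$. Each $V_j$ is connected in $G(H)\cup F$, and contracting these sets gives $H\cup F'$. So simulating $\Pi_{F,\sigma,\tau}$ on $G(H)$ gives a correct protocol for $(F',\sigma',\tau')$. The first message of $j$ is the list of first messages of $Z_j$, and it does not depend on $(F',\sigma',\tau')$.

\emph{Leaf-blindness.} Compare the cases $N_H(j)=\emptyset$ and $N_H(j)=\{k\}$. In both, each mover of $S_j$ visits exactly one group, so its first message is the same by Lemma~\ref{lem:movers}. The visitors of $j$ are $S_j$ in the first case and $S_j\sd D_{jk}$ in the second. So the first messages of $B_j$ are the same by Lemma~\ref{lem:exchange}.
\end{proof}

\section{A Round Lower Bound for Connectivity}

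We now combine leaf-blindness with Lemma~\ref{lem:pattern} to make the first round independent of the input. Repeating this removes all rounds.

\subsection{The Adversary}

\begin{theorem}\label{thm:main}
There is a constant $s_0$ such that the following holds for all integers $n\ge2$, $r\ge0$ and $s\ge\max\{s_0,\log n\}$. If $\Conn(n,s,r)$ has a protocol, then
\[
n<s^{\,2\cdot15^r-1}.
\]
\end{theorem}

The conclusion implies $r>\log_{15}\frac{\log n}{2\log s}$, which gives Result~\ref{res:main}.

We first describe how to remove one round. Suppose that $\Conn(n,s,r)$ has a protocol, and that $n'$ is an integer, where
\begin{equation}\label{eq:step}
r\ge1,\qquad s\ge\max\{s_0,\log n\},\qquad n'\ge2,\qquad n\ge(n')^3s^{11}.
\end{equation}
Set
\[
s_1=128Cs^4,\quad a=2n'-1,\quad m=512(n')^2s_1,\quad K=2n'm,\quad n_1=4000C^2Ks^6 .
\]
Here $n_1$ is an absolute constant times $(n')^3s^{10}$. We fix $s_0\ge2$ so large that $s\ge s_0$ implies $2n_1+2\le(n')^3s^{11}$ and $4s_1\le s^5$.

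\begin{mdframed}
An \textbf{adversary} that fixes the first round.
\begin{enumerate}
\item Apply Lemma~\ref{lem:twin} to obtain an $(n_1,s,r)$-scheme. Apply Lemma~\ref{lem:blind} to obtain a leaf-blind $(K,s_1,r)$-scheme. From now on, $f_v$ and $\Pi_{F,\sigma,\tau}$ refer to the leaf-blind scheme.

\item Choose a set $W\subseteq[K]$ of size $n'$. For each $v\in W$, choose a set $L_v\subseteq[K]\setminus W$, a message $M_v$, and a list $\mathcal L_v$ of at most $a2^{s_1+1}$ subsets of $L_v$, such that:
\begin{itemize}
\item the sets $L_v$ are pairwise disjoint;
\item every $Y\subseteq W\setminus\{v\}$ satisfies $f_v(Y\cup P)=M_v$ for some $P\in\mathcal L_v$.
\end{itemize}

\item Fix distinct terminals $\sigma,\tau\in W$. Let $F$ join each $v\in W$ to all of $L_v$, and join $\sigma$ to every vertex outside $W\cup\bigcup_{v\in W}L_v$.

\item Given a graph $H$ on $W$, let $P_v(H)$ be the first $P\in\mathcal L_v$ with $f_v(N_H(v)\cup P)=M_v$. Let $H^+$ be the graph on $[K]$ obtained from $H$ by joining each $v\in W$ to $P_v(H)$. Run $\Pi_{F,\sigma,\tau}$ on $H^+$.
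\end{enumerate}
\end{mdframed}

\begin{lemma}\label{lem:possible}
Steps 1 and 2 can be carried out.
\end{lemma}
\begin{proof}
For Step 1, we have $n\ge2n_1+2$ and $s\ge\log n_1$. So Lemma~\ref{lem:twin} applies, and \eqref{eq:size} holds with $n_1$ in place of $n$.

For Step 2, choose uniformly at random distinct vertices $v_1,\dots,v_{2n'}\in[K]$, together with pairwise disjoint sets $L_{v_1},\dots,L_{v_{2n'}}$ of $m-a$ further vertices each. This uses $2n'(1+m-a)\le K$ vertices. For $c\in[2n']$, put
\[
A_c=\{v_1,\dots,v_{2n'}\}\setminus\{v_c\},\qquad U_c=A_c\cup L_{v_c}.
\]
Then $|A_c|=a$ and $|U_c|=m\ge128a^2s_1$. Conditioned on $v_c$ and $U_c$, the set $A_c$ is by symmetry a uniformly random $a$-subset of $U_c$. Apply Lemma~\ref{lem:pattern} to the restriction of $f_{v_c}$ to $2^{U_c}$. It gives a message $M_{v_c}$ for which $A_c$ has property $(*)$ with probability at least $\frac12$.

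Hence, in some outcome, at least $n'$ indices $c$ have property $(*)$. Let $W$ consist of $n'$ of the corresponding vertices $v_c$, with the lists given by $(*)$. These lists consist of subsets of $U_c\setminus A_c=L_{v_c}$. They work for all subsets of $W\setminus\{v_c\}$, because this set lies in $A_c$.
\end{proof}

\begin{lemma}\label{lem:constant}
The first round of $\Pi_{F,\sigma,\tau}$ on $H^+$ is the same for all graphs $H$ on $W$.
\end{lemma}
\begin{proof}
Each $v\in W$ sends $M_v$, by the choice of $P_v(H)$. Each $w\notin W$ has degree at most one in $H^+$, because the sets $L_v$ are disjoint. Since the scheme is leaf-blind, $w$ sends $f_w(\emptyset)$.
\end{proof}

It remains to check that the vertices of $W$ can run the other rounds on their own.

\begin{lemma}[Round elimination]\label{lem:elim}
Under~\eqref{eq:step}, a protocol for $\Conn(n,s,r)$ yields a protocol for $\Conn(n',s^5,r-1)$.
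\end{lemma}
\begin{proof}
Identify $W$ with $[n']$ so that $\sigma$ and $\tau$ are the terminals, and write $\Pi=\Pi_{F,\sigma,\tau}$. On input $H$, each vertex $v$ can compute $P_v(H)$, and hence $N_{H^+}(v)$, from $N_H(v)$.

In round $\ell\in[r-1]$ of the new protocol, $v$ broadcasts its message from round $\ell+1$ of $\Pi$ on $H^+$. In round $1$, it also broadcasts the index of $P_v(H)$ in $\mathcal L_v$. Since $a\le n\le2^{s_1}$, the index takes at most $2s_1+1$ bits. So every message has at most $3s_1+1\le s^5$ bits.

We claim that, for $0\le\ell\le r-1$, the first $\ell$ rounds of the new protocol determine the first $\ell+1$ rounds of $\Pi$ on $H^+$. For $\ell=0$, this is Lemma~\ref{lem:constant}. Let $\ell\ge1$ and assume the claim for $\ell-1$. Then every $v\in W$ knows the first $\ell$ rounds of $\Pi$ and can compute the message it has to send. The indices broadcast in round $1$ determine the neighborhoods in $H^+$ of all vertices outside $W$. So, at the end of round $\ell$, their messages in round $\ell+1$ of $\Pi$ are determined as well. This proves the claim.

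In particular, the new transcript determines the answer of $\Pi$, which we output. The graph $H^+\cup F$ is $H$ with leaves attached. It is connected exactly when $H$ is, and it separates $\sigma$ from $\tau$ exactly when $H$ does. Hence the answer is correct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $e_r=2\cdot15^r-1$ and use induction on $r$. For $r=0$ there is no protocol, because the complete graph and the empty graph need different answers.

Let $r\ge1$, and suppose that there is a protocol with $n\ge s^{e_r}$. Put $n'=(s^5)^{e_{r-1}}\ge2$. Since $15e_{r-1}+11=2\cdot15^r-4\le e_r$, we have $(n')^3s^{11}\le n$. Lemma~\ref{lem:elim} gives a protocol for $\Conn(n',s^5,r-1)$. Also $s^5\ge\max\{s_0,\log n'\}$. The induction hypothesis now gives $n'<(s^5)^{e_{r-1}}$, a contradiction.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:more}
With messages of polylogarithmic length, each of the following requires $\Omega(\log\log n)$ rounds:
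\begin{enumerate}
\item deterministically deciding connectivity, deciding whether two given vertices are connected, or computing the components or a spanning forest;
\item deterministically deciding bipartiteness;
\item deciding connectivity with shared randomness and error at most $2^{-n^\varepsilon}$ on every input, for any fixed $0<\varepsilon\le1$.
\end{enumerate}
\end{corollary}
\begin{proof}
Each task in the first item solves our game, so Theorem~\ref{thm:main} applies.

For the second item, given $G$ on $[n]$, build a graph on $[n]\times\{0,1\}$ by joining $(u,0)$ to $(v,1)$ whenever $u=v$ or $uv$ is an edge of $G$. This graph is bipartite, and its components correspond to those of $G$. Adding the edge between $(1,0)$ and $(2,0)$ creates an odd cycle exactly when $1$ and $2$ are connected in $G$. Add an isolated vertex if an odd number of vertices is needed, and apply Lemma~\ref{lem:sim} with $Z_v=\{v\}\times\{0,1\}$.

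For the third item, let $n_0=\lfloor n^{\varepsilon/2}\rfloor$. Consider the inputs that consist of a graph on $[n_0]$ with all other vertices attached as leaves to vertex $1$. There are fewer than $2^{n^\varepsilon}$ of them, so some fixed random string is correct on all of them. By Lemma~\ref{lem:sim}, this gives a deterministic protocol on $n_0$ vertices, to which Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
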